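\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\db}{\overline\partial}
\newcommand{\ddb}{\sqrt{-1}\,\partial\overline\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\pw}{Petersson-Weil}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Asymptotic geometry of moduli spaces of Higgs bundles}
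\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the behaviour at infinity of the Petersson-Weil metric
on moduli spaces of stable Higgs bundles over a compact K\"ahler
manifold. If the discriminant vanishes, then on a dense open subset
of every component the metric is exponentially close, with all
derivatives, to a semi-flat hyper-K\"ahler metric. The spectral
varieties may be singular, reducible or non-reduced. Over a Riemann
surface, for coprime rank and degree, we treat every fiber of the
Hitchin map: near it the metric is invariant, up to an exponentially
small error, under the torus of flat unitary line bundles on the
spectral curve. For arbitrary Chern classes we show that the rank of
the natural holomorphic $2$-form is twice that of the Hitchin map.
\end{abstract}

\maketitle

\section{Introduction}

Stable Higgs bundles $(E,\varphi)$ on a compact K\"ahler manifold $X$
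carry Hermitian-Yang-Mills metrics, by theorems of Hitchin \cite{Hi1}
and Simpson \cite{Si1}. The $L^2$ norm of harmonic forms then defines
a K\"ahler form $\omega_{PW}$ on their moduli spaces. Biswas and
Schumacher \cite{BS} studied this generalized \pw\ form for arbitrary
Chern classes, along with a closed holomorphic $2$-form $\pi$. On a
Riemann surface the two forms make up Hitchin's hyper-K\"ahler
structure. In higher dimension they do so when the discriminant of
$E$ vanishes (see \cite{Fu} and \cite[Section 8]{BS}).

Our purpose is to describe this metric at the points $(E,t\varphi)$
as $t\to\infty$. For a Riemann surface, Gaiotto, Moore and Neitzke
\cite{GMN} predicted that over the smooth spectral curves it is
exponentially close to an explicit semi-flat metric. In rank two,
Mazzeo, Swoboda, Weiss and Witt \cite{MSWW} proved polynomial decay,
and Dumas and Neitzke \cite{DN} proved exponential decay on the
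Hitchin section. Exponential decay in arbitrary rank is due to
Fredrickson \cite{Fr} and, for all smooth spectral curves, to
Mochizuki \cite{Mo2}. Hitchin \cite{Hi2} asked the same question for
the integrable subsystems lying over singular curves, and He, Horn
and Li \cite{HHL} answered it for ${\rm SL}_2$. These proofs depend
on the behaviour of the hermitian metric near the branch points of
the spectral cover, which is hard to control for general
singularities or when $\dim X>1$.

We show that no such information is needed. Let $\Sigma\subset T^*X$
be the spectral variety of $(E,\varphi)$, and let $n=\dim X$.
Tensoring with flat line bundles on $\Sigma$ gives a linear map $j$
from $H^1(\Sigma,\C)$ to the space of infinitesimal deformations. We
prove that the \pw\ norm at $(E,t\varphi)$ satisfies
$$
|j\ol\gamma|_t^2-|j\gamma|_t^2\,=\,
\ii\int_\Sigma\gamma\wedge\ol\gamma\wedge
\frac{\omega_X^{n-1}}{(n-1)!}+O(e^{-\eps t})
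$$
(Theorem \ref{thm:bil}). This asymptotic form of Riemann's bilinear
relations holds with no assumption on $\Sigma$ or on the Chern
classes. The reason is that $\gamma$ has a representative which is
locally pulled back from $X$. One then needs estimates only between
sheets of $\Sigma$ which stay apart.

For arbitrary Chern classes, the generic rank of $\pi$ on a component
of the moduli space turns out to be twice the generic rank of the
Hitchin map. When $\pi$ is non-degenerate, the general fibers are
unions of Lagrangian tori, on which the metric becomes flat
exponentially fast (Theorem \ref{thm:rank}).

In Section \ref{sec:sf} we assume that the discriminant vanishes. On
a dense open subset of every component we construct a semi-flat
hyper-K\"ahler form $\omega_{sf}$ and prove that
$$
\omega_{PW}\,=\,\omega_{sf}+O(e^{-\eps t})
$$
with all derivatives (Theorem \ref{thm:sf}). Thus exponential
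convergence to a semi-flat metric holds over every compact K\"ahler
manifold.

In Section \ref{sec:sing} we return to Riemann surfaces, with coprime
rank and degree, and consider an arbitrary fiber of the Hitchin map.
The torus $H^1(\Sigma,U(1))$ acts on a neighborhood of this fiber,
and we show that it acts by isometries up to an error
$O(e^{-\eps t})$ (Theorem \ref{thm:sym}). This answers Hitchin's
question in every rank, for irreducible nodal curves and coprime
degree (Corollary \ref{cor:nodal}).

The exponent $\eps$ is not optimized here. For non-zero discriminant,
the convergence transverse to the fibers is proved only in
$L^1_{loc}$. Several tools are borrowed. Proposition \ref{prop:dec}
adapts Simpson's main estimate \cite{Si2} and Mochizuki's asymptotic
decoupling \cite{Mo1}. Stokes' theorem was used to remove the
contribution of the branch points in \cite{DN}, in a different form.
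The passage from potentials to metrics by Savin's theorem follows
Li's work on collapsing Calabi-Yau metrics \cite{Li}.

\section{Basic definitions}

Let $(X,\omega_X)$ be a compact connected K\"ahler manifold of
dimension $n$. We put $\Omega_X=\omega_X^{n-1}/(n-1)!$ and
$\Delta=\ii\Lambda\partial\db$ on functions. A Higgs bundle consists
of a holomorphic vector bundle $E$, of rank $r$, and a holomorphic
$\End(E)$-valued $1$-form $\varphi$ with commuting components. All
Higgs bundles below are stable, and $\cM$ is their reduced moduli
space. The positive constants $C$ and $\eps$ may change from line to
line, but never depend on $t$.

For $t\geq1$ we equip $E$ with the Hermitian-Yang-Mills metric of
$(E,t\varphi)$. Its Chern connection $\nabla=\partial+\db$ has
curvature $F$ satisfying
\begin{equation}\label{hym}
\ii\Lambda F+t^2\sum_k[\varphi_k,\varphi_k^*]
={\rm const}\cdot{\rm id}_E\, ,
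\end{equation}
where the $\varphi_k$ are the components of $\varphi$ in a unitary
coframe. Adjoints, pointwise norms $|\cdot|$ and $L^2$ norms
$\|\cdot\|$ refer to this metric.

Let $d_t=\db+t[\varphi,\cdot\,]$ act on $\End(E)$-valued forms. An
infinitesimal deformation, in which the Higgs field $t\varphi$ varies
by $a$ and $\db$ varies by $b$, is given by the class of $a+b$ in the
first cohomology of $d_t$. Its \pw\ norm is the $L^2$ norm of the
harmonic representative, which is the smallest $L^2$ norm in the
class. Following \cite{BS}, up to sign conventions, we set
$$
\pi(u,v)=\ii\int_X\tr(u\wedge v)\wedge\Omega_X\, ,\qquad
\iota(a+b)=a^*-b^*\, .
$$
The form $\pi$ descends to cohomology, $\iota$ is an antilinear
isometry with $\iota^2=-1$, and $\langle u,v\rangle=\pi(u,\iota v)$.

Let $S\subset\cM$ be a locally closed complex submanifold. We denote
by $\omega_t$ and $|\cdot|_t$ the pull-backs to $S$ of the \pw\ form
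and norm under $(E,\varphi)\mapsto(E,t\varphi)$, and we put
$\mu_t=\|t\varphi\|^2$. The pull-back of $\pi$ is $t\pi$, so that
\begin{equation}\label{cs}
t\,|\pi(\xi,\eta)|\leq|\xi|_t\,|\eta|_t\, .
\end{equation}

\begin{definition}
The {\it spectral variety} $\Sigma\subset T^*X$ is the set of joint
eigenvalues of $\varphi$. Integrals over $\Sigma$ are taken with the
multiplicities of the eigenvalues. The {\it Hitchin map} is
$h(E,\varphi)=(\tr\varphi^k)_{1\leq k\leq r}$, with values in
$\bigoplus_kH^0(X,{\rm Sym}^kT^*X)$.
\end{definition}

The projection $p:T^*X\to X$ is finite and open on $\Sigma$. The
point $h(E,\varphi)$ determines $\Sigma$ with its multiplicities. If
$\lambda$ is the tautological $1$-form on $T^*X$, we define
$$
A(E,\varphi)=\ii\int_\Sigma\lambda\wedge\ol\lambda\wedge\Omega_X\, .
$$

\begin{lemma}\label{lem:boch}
Every smooth section $s$ of $\End(E)$ satisfies
$\|d_ts^*\|=\|d_ts\|$. If $s$ is a local section with $d_ts=0$, then
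\begin{equation}\label{boch}
\Delta|s|^2=|\partial s|^2+t^2|[\varphi^*,s]|^2\, .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{hym}, we have pointwise
$$
\langle[\ii\Lambda F,s],s\rangle
=t^2|[\varphi,s]|^2-t^2|[\varphi^*,s]|^2\, .
$$
The integral of the left side is $\|\partial s\|^2-\|\db s\|^2$. For
holomorphic $s$ the left side equals $|\partial s|^2-\Delta|s|^2$.
\end{proof}

\begin{lemma}\label{lem:scal}
On $S$ we have $t\frac{d}{dt}\omega_t=2\ddb\mu_t$.
\end{lemma}

\begin{proof}
Consider the family $(E_s,z\varphi_s)$ over $S\times\C^*$, with its
closed \pw\ form $\omega$ and the function $\mu=\|z\varphi\|^2$. By
\cite[Proposition 3.4]{BS}, the $(1,0)$-part of the harmonic
representative $\eta$ of a tangent vector is the covariant derivative
of the Higgs field along that vector. Hence
\begin{equation}\label{dmu}
\partial\mu(\eta)=\langle\eta,z\varphi\rangle\, .
\end{equation}
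Since $z\varphi$ represents $z\partial_z$, the contraction of
$\omega$ with $z\partial_z$ is $\ii\,\db\mu$. Now apply Cartan's
formula to $t\partial_t=z\partial_z+\ol z\partial_{\ol z}$.
\end{proof}

\section{Estimates for large Higgs fields}

We use Henrici's inequality \cite{He}: a matrix $f$ with eigenvalues
$f_1,\dots,f_r$ satisfies
\begin{equation}\label{hen}
0\leq|f|^2-\sum|f_i|^2\leq C_r\,|[f,f^*]|\, .
\end{equation}
We also use that a function $w$ on a coordinate ball $\{|z|<1\}$ with
\begin{equation}\label{ko}
\Delta w\geq\eps\,\max(w-C,0)^2
\end{equation}
satisfies $w\leq C+C'(1-|z|^2)^{-2}$, where $C'$ depends only on
$\eps$ and the metric. This follows from the maximum principle.

\begin{proposition}\label{prop:dec}
Let $U'\Subset U$ be coordinate balls. Suppose that over $U$ the
eigenvalues of $\varphi$ are bounded by $R$, and that $\Sigma$ is a
union of open and closed subsets $\Sigma_\alpha$ whose fibers have
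mutual distance at least $\delta>0$. Let $P_\alpha$ be the
corresponding holomorphic projectors of $E|_U$. Then on $U'$
\begin{gather}
|\varphi|+|P_\alpha|\leq C\, ,\qquad
|[P_\alpha,s]|\leq C\,|[\varphi,s]|\quad\text{for all }s\in\End(E)\, ,
\label{dec1}\\
\sup_{U'}|P_\alpha-P_\alpha^*|+\|\partial P_\alpha\|_{L^2(U')}
\leq Ce^{-\eps t}\, .\label{dec2}
\end{gather}
The constants depend only on $\omega_X$, $U$, $U'$, $r$, $R$ and
$\delta$.
\end{proposition}

\begin{proof}
We shrink $U$ slightly at each step. A coordinate component $f$ of
$\varphi$ satisfies $d_tf=0$. By \eqref{boch} and \eqref{hen}, the
function $|f|^2$ satisfies \eqref{ko}. So $|\varphi|\leq C$.

At a given point there are at most $r$ eigenvalues. Hence there is a
unit tangent vector $v$ on which eigenvalues from different
$\Sigma_\alpha$ differ by at least $\delta'=\delta'(\delta,r,n)>0$.
Put $f=\varphi(v)$. Then $P_\alpha$ is the Cauchy integral of
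$(z-f)^{-1}$ over a contour of bounded length at distance at least
$\delta'/2$ from the spectrum of $f$. On this contour the resolvent
is bounded, by Cramer's rule, and
$$
[(z-f)^{-1},s]=(z-f)^{-1}[f,s](z-f)^{-1}\, .
$$
This proves \eqref{dec1}.

Let $P=P_\alpha$ and $w=|P|^2-\rk P=\frac12|P-P^*|^2$. In a suitable
unitary frame
$P=\left(\begin{smallmatrix}1&N\\0&0\end{smallmatrix}\right)$, so
$|[P,P^*]|^2\geq2|N|^2=2w$. Using \eqref{boch} for $P$, and
\eqref{dec1} for $s=P^*$, we get
$$
\Delta w\geq|\partial P|^2+C^{-1}t^2w\, .
$$
On a ball $|z-z_0|\leq\rho$ compare $w$ with
$C\exp(\eps t(|z-z_0|^2-\rho^2))$, for small $\eps$. The maximum
principle gives $w(z_0)\leq Ce^{-\eps\rho^2t}$. Integrating the same
differential inequality against a cut-off function bounds
$\partial P$.
\end{proof}

\begin{proposition}\label{prop:en}
On $S$ we have
$$
\omega_t=\omega_1+\ddb\left((t^2-1)A+\psi_t\right)\, ,
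$$
where $\psi_t/t\to0$ in $L^1_{loc}(S)$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:scal} we can take
$\psi_t=2\int_1^t(\mu_\tau-\tau^2A)\,d\tau/\tau$. Let $e_t$ be
$|\varphi|^2$ minus the sum of the squared norms of the $r$
eigenvalues, so that $\mu_t-t^2A=t^2\int_Xe_t$. It suffices to show
that $t\int_Xe_t$ is locally uniformly bounded on $S$ and tends to
zero pointwise.

By \eqref{hen}, $0\leq e_t\leq C\sum_k|[\varphi_k,\varphi_k^*]|$.
Apply \eqref{boch} to the coordinate components of $\varphi$, which
are bounded, and integrate against cut-off functions. This gives
$\|te_t\|\leq C$.

Near a point of $X$ where the number of distinct eigenvalues
$\lambda_\alpha$ is maximal, write
$\varphi=\sum\lambda_\alpha P_\alpha+\varphi'$ with $\varphi'$
nilpotent. For a coordinate component $f$ of $\varphi'$, the function
$w=|tf|^2$ satisfies $\Delta w\geq\eps w^2$. So $|\varphi'|\leq C/t$
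near this point. As $P_\alpha$ commutes with $\varphi$ and
$\varphi'$, the estimate \eqref{dec2} now gives $e_t=O(t^{-2})$
there. Thus $te_t$ is bounded in $L^2(X)$ and tends to zero almost
everywhere. It therefore tends to zero in $L^1(X)$.
\end{proof}

\section{Twisting and the bilinear relations}

\begin{definition}
A smooth form on an open subset of $T^*X$ is {\it basic} if it is
locally the pull-back of a form on $X$.
\end{definition}

\begin{lemma}\label{lem:basic}
Every class in $H^1(\Sigma,\R)$ is represented by a closed real basic
$1$-form on a neighborhood of $\Sigma$.
\end{lemma}

\begin{proof}
The sheaf-theoretic inverse image on $\Sigma$ of the de Rham complex
of $X$ resolves the constant sheaf. Its terms are acyclic, because
$\Sigma\to X$ is finite and their direct images are fine. Sections
over the compact set $\Sigma$ extend to a neighborhood.
\end{proof}

Let $\gamma$ be a closed complex basic $1$-form on an open set
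$V\subset T^*X$, and let $K\subset V$ be compact. At a point of
$V\cap T_x^*X$, the form $\gamma$ is the pull-back of a germ at $x$,
and this germ is a locally constant function of the point. So $X$ is
covered by finitely many balls $U'\Subset U$ with the following
property: over $U$, the set $K$ splits into finitely many pieces at
positive mutual distance, and near each piece $\gamma$ is the
pull-back of a closed form $\gamma_\alpha$ on $U$. For a Higgs bundle
with $\Sigma\subset K$, let $P_\alpha$ be the projectors belonging to
these pieces. The forms
$$
\gamma(\varphi)=\sum_\alpha\gamma_\alpha P_\alpha\, ,\qquad
u_\gamma=\sum_\alpha\gamma_\alpha^{0,1}P_\alpha
$$
are globally defined on $X$, and
$$
d_tu_\gamma=0\, ,\qquad u_\gamma\wedge u_\gamma=0\, .
$$
Replacing $\db$ by $\db+u_\gamma$ and keeping $\varphi$, we obtain a
new Higgs bundle, the {\it twist} of $(E,\varphi)$ by $\gamma$. We
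write $j\gamma$ for the class of $u_\gamma$.

If $\gamma_\alpha=dg_\alpha$, then $\exp(\sum g_\alpha P_\alpha)$
identifies the twist locally with $(E,\varphi)$. Two such
identifications differ by a combination of spectral projectors with
constant coefficients, which preserves every saturated
$\varphi$-invariant subsheaf. So these subsheaves move in flat
families along the twists by $z\gamma$, $z\in\C$. Their degrees do
not change, and the twist is again stable.

The construction is holomorphic in $\gamma$ and in families. It
defines an action, commuting with $h$, on the open set
$\{\Sigma\subset V\}$ of $\cM$. If the class of $\gamma$ on $\Sigma$
lies in $H^1(\Sigma,2\pi\ii\,\Z)$, then $\gamma=dG/G$ near $\Sigma$
for a basic function $G$, and the twist is trivial. Likewise
$j\gamma$ depends only on the class of $\gamma$ in $H^1(\Sigma,\C)$.
Choosing basic representatives of an integral basis, we find that the
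compact torus
$$
\T=H^1(\Sigma,\ii\,\R)/H^1(\Sigma,2\pi\ii\,\Z)
$$
acts holomorphically on the inverse image under $h$ of a neighborhood
of $h(E,\varphi)$.

\begin{lemma}\label{lem:key}
Put $\ell_\gamma(s)=\langle d_ts,u_\gamma\rangle$. Then every smooth
section $s$ of $\End(E)$ satisfies
$$
\left|\ell_\gamma(s)-\ol{\ell_{\ol\gamma}(s^*)}\right|
\leq Ce^{-\eps t}\,\|d_ts\|\, ,
$$
with constants depending only on $X$, $\omega_X$, $r$, $K$ and
$\gamma$.
\end{lemma}

\begin{proof}
By definition and by consideration of types,
$$
\ell_\gamma(s)-\ol{\ell_{\ol\gamma}(s^*)}
=-\ii\int_X\sum_\alpha
\tr\left(P_\alpha^*\,\db s+P_\alpha\,\partial s\right)
\wedge\ol{\gamma_\alpha}\wedge\Omega_X\, .
$$
The form $\tr(s\,\ol\gamma(\varphi))\wedge\Omega_X$ is globally
defined. By Stokes' theorem,
$$
\int_X\sum_\alpha\tr\left(P_\alpha\,\db s+P_\alpha\,\partial s
+s\,\partial P_\alpha\right)\wedge\ol{\gamma_\alpha}\wedge\Omega_X=0\, .
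$$
Hence the difference equals
$$
\ii\int_X\sum_\alpha\tr\left((P_\alpha-P_\alpha^*)\,\db s
+s\,\partial P_\alpha\right)\wedge\ol{\gamma_\alpha}\wedge\Omega_X\, .
$$
The first term is controlled by \eqref{dec2}. For the second, $P^2=P$
implies $\partial P=[[\partial P,P],P]$. So \eqref{dec1} gives
$$
|\tr(s\,\partial P_\alpha)|
=|\tr([\partial P_\alpha,P_\alpha]\,[P_\alpha,s])|
\leq C\,|\partial P_\alpha|\,|[\varphi,s]|\, ,
$$
and \eqref{dec2} applies again.
\end{proof}

The right side of this estimate involves only $d_ts$, and not $s$
itself. For this reason the next theorem needs no bound for the
Green's operator.

\begin{theorem}\label{thm:bil}
For every stable Higgs bundle of rank $r$ with $\Sigma\subset K$ and
every $t\geq1$,
$$
\left|\,|j\ol\gamma|_t^2-|j\gamma|_t^2
-\ii\int_\Sigma\gamma\wedge\ol\gamma\wedge\Omega_X\right|
\leq Ce^{-\eps t}\, .
$$
The constants depend only on $X$, $\omega_X$, $r$, $K$ and $\gamma$.
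\end{theorem}

\begin{proof}
By \eqref{dec1} and \eqref{dec2},
$\tr(P_\alpha P_\beta^*)=\delta_{\alpha\beta}\rk P_\alpha
+O(e^{-\eps t})$. Therefore $\|u_\gamma\|$ and $\|u_{\ol\gamma}\|$
are bounded, and
$$
\|u_{\ol\gamma}\|^2-\|u_\gamma\|^2
=\ii\int_\Sigma\gamma\wedge\ol\gamma\wedge\Omega_X+O(e^{-\eps t})\, .
$$
Choose $s$ such that $u_\gamma+d_ts$ is harmonic. Then
$\|d_ts\|\leq\|u_\gamma\|\leq C$. By Lemmas \ref{lem:boch} and
\ref{lem:key},
\begin{align*}
|j\ol\gamma|_t^2&\leq\|u_{\ol\gamma}+d_ts^*\|^2\\
&\leq\|u_{\ol\gamma}\|^2+2\re\ell_\gamma(s)+\|d_ts\|^2+Ce^{-\eps t}\\
&=|j\gamma|_t^2+\|u_{\ol\gamma}\|^2-\|u_\gamma\|^2+Ce^{-\eps t}\, .
\end{align*}
Exchanging $\gamma$ and $\ol\gamma$ gives the opposite inequality.
\end{proof}

By polarization, the constants are uniform when $\gamma$ ranges over
a bounded subset of a finite dimensional space.

\section{The holomorphic $2$-form and the Hitchin map}

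In this section the Chern classes are still arbitrary.

\begin{definition}\label{def:reg}
A locally closed submanifold $S\subset\cM$ is {\it regular} if it is
preserved by twisting, $h|_S$ has constant rank $b$, and locally on
$S$ the following hold.
\begin{enumerate}
\item[(i)] The groups $H^1(\Sigma_s,\C)$ form a local system.
\item[(ii)] The total spectral variety in $T^*X\times S$ has a
resolution $Y$ such that $Y\to S$ is a submersion. Each component of
each fiber $Y_s$ meets the inverse image of the open subset of
$X\times S$ where the number of distinct eigenvalues is maximal.
\end{enumerate}
\end{definition}

Let $M$ be an irreducible component of $\cM$. Let $M'\subset M$
consist of the smooth points of $\cM$ near which $h$ has constant
rank and (i), (ii) hold. By constructibility of direct images and
generic smoothness, $M'$ is open and dense in $M$. It is preserved by
scaling and by twisting. So $M'$ is regular. Its spectral varieties
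may have arbitrary singularities and multiplicities.

Let $S$ be regular, and let $\nu:Y_s\to\Sigma_s$ be the projection.
We compute integrals over $\Sigma_s$ on $Y_s$, with the appropriate
multiplicity on each component.

\begin{lemma}\label{lem:per}
For $\xi\in T_sS$, the derivatives of the eigenvalues along $\xi$
define a closed holomorphic $1$-form $\lambda_\xi$ on $Y_s$. It
vanishes if and only if $dh(\xi)=0$, its class lies in
$\nu^*H^1(\Sigma_s,\C)$, and
\begin{equation}\label{ham}
\pi(\xi,j\gamma)
=\ii\int_{\Sigma_s}\lambda_\xi\wedge\gamma\wedge\Omega_X\, .
\end{equation}
\end{lemma}

\begin{proof}
The form $\lambda$ is closed on $Y_s$. For $n\geq2$ this follows from
$\int_{Y_s}d\lambda\wedge d\ol\lambda\wedge\omega_X^{n-2}=0$. By
Sard's theorem, $d\lambda$ then vanishes on every real analytic
submanifold of $T^*X$ contained in $\Sigma_s$. By Stokes' theorem for
subanalytic chains, $\lambda$ has period zero on each $1$-cycle of
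$Y_s$ whose image bounds in $\Sigma_s$. Hence $[\lambda]$ is a
holomorphic section of the flat subbundle $\nu^*H^1(\Sigma_s,\C)$ of
$H^1(Y_s,\C)$.

Its Gauss-Manin derivative along $\xi$ lies in the same subbundle. It
is represented by the contraction $\lambda_\xi$ of $d\lambda$ with a
lift of $\xi$. On $Y_s$ this contraction does not depend on the lift,
so it is holomorphic. Where the number of eigenvalues is maximal, it
is given by the derivatives $\dot\lambda_\alpha$ of the distinct
eigenvalues. If $m_\alpha$ are their multiplicities, the components
of $dh(\xi)$ are $k\sum m_\alpha\lambda_\alpha^{k-1}
\dot\lambda_\alpha$. By Vandermonde's determinant, they all vanish if
and only if all $\dot\lambda_\alpha$ do.

Finally, represent $\xi$ by a form with $(1,0)$-part $a$, and
differentiate $\tr(P_\alpha\varphi)=m_\alpha\lambda_\alpha$. Since
$\dot P_\alpha=[[\dot P_\alpha,P_\alpha],P_\alpha]$ and $P_\alpha$
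commutes with $\varphi$, we get
\begin{equation}\label{trace}
\tr(P_\alpha a)=m_\alpha\dot\lambda_\alpha\, .
\end{equation}
This gives \eqref{ham}.
\end{proof}

The function $A$ is the value of a flat hermitian form on the
holomorphic section $[\lambda]$. So $\omega_B:=\ddb A$ is the form
associated with
$$
g_B(\xi,\eta)=\ii\int_{\Sigma_s}
\lambda_\xi\wedge\ol{\lambda_\eta}\wedge\Omega_X\, .
$$
By the lemma, $g_B$ is a positive definite metric on $T_sS/T^v$,
where $T^v$ denotes the kernel of $dh$ in $T_sS$.

\begin{theorem}\label{thm:rank}
Let $S$ be regular.
\begin{enumerate}
\item[(i)] The fibers of $h|_S$ are isotropic for $\pi$, and $\pi|_S$
has rank $2b$.
\item[(ii)] The forms $t^{-2}\omega_t$ converge to $\omega_B$ in
$L^1_{loc}(S)$.
\item[(iii)] Assume that $\pi|_S$ is non-degenerate. Then the
connected components of the fibers are compact complex tori, and they
are orbits of $\T$. Let $g_F$ be the metric on them which is dual to
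$g_B$ under $\pi$. Then $g_F$ is flat, and locally uniformly on $S$
$$
|v|_t^2=\left(1+O(e^{-\eps t})\right)g_F(v,v)
\qquad\text{for }v\in T^v\, .
$$
\end{enumerate}
\end{theorem}

\begin{proof}
(i) On a fiber the function $A$ is constant. By Proposition
\ref{prop:en}, applied to the fiber, the positive forms $\omega_t/t$
tend weakly to zero on it. So \eqref{cs} shows that $T^v$ is
isotropic.

Given $\xi$, choose by Lemmas \ref{lem:basic} and \ref{lem:per} a
closed basic form $\gamma_\xi$ with
$\nu^*[\gamma_\xi]=[\lambda_\xi]$. Since $S$ is preserved by
twisting, $j\ol{\gamma_\xi}$ lies in $T^v$. By \eqref{ham},
\begin{equation}\label{dual}
\pi(\eta,j\ol{\gamma_\xi})=g_B(\eta,\xi)\, .
\end{equation}
Thus $\pi$ embeds $T_sS/T^v$ in the dual of the isotropic subspace
$T^v$, and so it has rank $2b$.

(ii) Let $\xi$ be a local vector field, and put $f_t=t^{-2}|\xi|_t^2$
and $f=g_B(\xi,\xi)$. By Proposition \ref{prop:en}, $f_t\to f$
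weakly. The harmonic representative of $\xi$ at $(E,t\varphi)$ has
$(1,0)$-part $ta$, where $a$ satisfies \eqref{trace}. The $P_\alpha$
become orthogonal, so
$\liminf|a|^2\geq\sum m_\alpha|\dot\lambda_\alpha|^2$ almost
everywhere on $X$. By Fatou's lemma, $\liminf f_t\geq f$. Now use
$|f_t-f|=f_t-f+2\max(f-f_t,0)$ and dominated convergence.

(iii) The right side of \eqref{ham} vanishes for $\gamma=\gamma_\xi$
and every tangent vector, by consideration of types. As $\pi$ is
non-degenerate, $j\gamma_\xi=0$. By \eqref{dual}, the map
$\xi\mapsto j\ol{\gamma_\xi}$ is an antilinear isometry from
$(T_sS/T^v,g_B)$ onto $(T^v,g_F)$. Theorem \ref{thm:bil} now reads
$$
|j\ol{\gamma_\xi}|_t^2=g_B(\xi,\xi)+O(e^{-\eps t})\, .
$$
By Definition \ref{def:reg}(i), the forms $\gamma_\xi$ for unit
vectors $\xi$ near a given point can be taken in a bounded subset of
a fixed finite dimensional space. So the estimate is locally uniform.

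Since $j\ol{\gamma_\xi}=j(\ol{\gamma_\xi}-\gamma_\xi)$, the orbits of
the compact torus $\T$ are open in the fibers. Hence they are the
connected components, and these are complex tori. Along such a torus
$j\ol{\gamma_\xi}$ is an invariant vector field of constant
$g_F$-length, so $g_F$ is flat.
\end{proof}

For line bundles on smooth Lagrangian subvarieties of a projective
symplectic manifold, the corresponding integrable systems were
constructed by Donagi and Markman \cite{DM}.

\section{The semi-flat metric}\label{sec:sf}

Let $S$ be regular, with $\pi|_S$ non-degenerate. Take a small ball
$B_0\subset S$ of dimension $b$ transverse to the fibers, and put
$S_0=\T\cdot B_0$. Then $h$ induces a proper submersion
$q:S_0\to B_0$, whose fibers are the orbits of $\T$.

Let $\omega$ be a closed real $(1,1)$-form on $S_0$ which is positive
on the fibers. We denote by $c(\omega)$ the form which it induces on
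$TS_0/T^v$, identified with the orthogonal complement of $T^v$. Then
\begin{equation}\label{push}
q_*\omega^{b+1}=(b+1)\int_{\rm fiber}c(\omega)\,\omega^b\, .
\end{equation}
The following lemma is known in essence (cf.\ \cite{GTZ,HT}).

\begin{lemma}\label{lem:sf}
There is a unique form $\omega_F=\omega_1+\ddb\rho$ on $S_0$ which is
$\T$-invariant and satisfies $c(\omega_F)=0$.
\end{lemma}

\begin{proof}
By the $\partial\db$-lemma on the fibers, we can choose a smooth
$\rho$ such that $\omega=\omega_1+\ddb\rho$ is flat on each fiber.
Let $\omega'$ be $\omega$ minus its average over $\T$. It is closed,
vanishes on the fibers and has average zero. Its contraction with a
lift of a $(1,0)$-vector of $B_0$ restricts to a closed $(0,1)$-form
on the fiber, independent of the lift. Such a form on a torus is
invariant. Having average zero, it vanishes. So $\omega'$ is
annihilated by vertical vectors. Being closed, it is invariant, and
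hence zero.

Thus $\omega$ is invariant, and $c(\omega)=q^*\chi$ for a form $\chi$
on the ball $B_0$. By \eqref{push}, $\chi$ is closed, and we take
$\omega_F=\omega-q^*\chi$. Two solutions agree on the fibers, so
their potentials differ by a function on $B_0$. The condition $c=0$
makes this function pluriharmonic.
\end{proof}

By uniqueness, the forms $\omega_F$ patch together on $S$. By Lemma
\ref{lem:scal}, we obtain the same form if we start from $\omega_t$
instead of $\omega_1$. By Theorem \ref{thm:rank}(iii), it therefore
induces the metric $g_F$ on the fibers.

\begin{definition}
The {\it semi-flat form} of $S$ is $\omega_{sf}=\omega_F+\omega_B$.
We put $\omega_{sf,t}=\omega_F+t^2\omega_B$.
\end{definition}

On $M'$, the form $\omega_{sf,t}$ is the pull-back of $\omega_{sf}$
under scaling by $t$.

\begin{theorem}\label{thm:sf}
Let $M$ be an irreducible component of $\cM$ on which
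$$
\int_X\left(2r\,c_2(E)-(r-1)\,c_1(E)^2\right)\wedge\omega_X^{n-2}=0\, ;
$$
there is no condition if $n=1$. Then $\pi$ is non-degenerate on $M'$,
and $(\omega_{sf},\pi)$ is a hyper-K\"ahler structure. On every
compact subset of $M'$, for all $k\geq0$ and $t\geq1$,
$$
\left|\nabla^k(\omega_t-\omega_{sf,t})\right|\leq C_k\,e^{-\eps t}\, ,
$$
where the norm and the connection are those of $\omega_{sf,t}$.
\end{theorem}

The proof uses the following consequence of Savin's theorem on small
perturbations.

\begin{lemma}\label{lem:savin}
Let $\omega$ range over K\"ahler forms on the unit ball of $\C^N$
which are uniformly positive and uniformly bounded in each $C^k$.
Suppose that $\omega+\ddb\phi$ is a K\"ahler form with the same
volume form as $\omega$. If $\sup|\phi|$ is small enough, then on the
ball of radius $1/4$ we have $\|\phi\|_{C^k}\leq C_k\sup|\phi|$ for
all $k$.
\end{lemma}

\begin{proof}
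Define the determinant to be zero on hermitian matrices which are not
positive. The equation $(\omega+\ddb\phi)^N=\omega^N$ is then
degenerate elliptic. It has the solution $\phi=0$, near which it is
smooth and uniformly elliptic. By \cite[Theorem 1.1]{Sa}, a solution
of such an equation which is small in $C^0$ is small in
$C^{2,\alpha}$ on the ball of radius $1/2$. Now apply the Schauder
estimates to
$\ddb\phi\wedge\sum_k\omega^k\wedge(\omega+\ddb\phi)^{N-1-k}=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sf}]
The first claim is known \cite{Fu}. We recall the argument, since the
deformations may be obstructed.

\smallskip
{\it Claim 1.} The harmonic forms representing the tangent space of
$M'$ at any point are preserved by $\iota$.

{\it Proof of Claim 1.} By \cite[Proposition 3.4]{Si1}, the
connection $\nabla+\varphi+\varphi^*$ is projectively flat. So on
$\End(E)$-valued forms, $d_1$ and $d'=\partial+[\varphi^*,\cdot\,]$
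have the same harmonic forms and satisfy the $d'd_1$-lemma, and the
deformation complex is formal \cite[Section 2]{Si3}. By \cite{GM},
the deformation space is isomorphic to the germ of the cone $Q$ of
harmonic $1$-forms $\eta$ for which $[\eta,\eta]$ is $d_1$-exact. At
a point of $M'$ the reduced germ is smooth. So $Q$ is a linear space
of the same dimension as the tangent space, and it contains the
tangent space. Hence the two are equal.

The map $\iota$ extends to an antilinear automorphism of the graded
Lie algebra of forms, given by $w\mapsto(-1)^{k+1}w^*$ in type
$(k,l)$, and this carries $d'$-exact forms to $d_1$-exact forms and
harmonic forms to harmonic forms. For $\eta\in Q$, the $d'$-closed
form $[\eta,\eta]$ is $d'$-exact. So $\iota\eta\in Q$, proving
Claim 1.

\smallskip
It follows that $t\pi$ is an isometry from the tangent space to its
dual for the metric $\omega_t$. In particular Theorem
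\ref{thm:rank}(iii) applies. As $T^v$ is Lagrangian, $c(\omega_t)$ is
dual under $t\pi$ to the restriction of $\omega_t$ to $T^v$. The same
is true of $\omega_{sf,t}$ by construction. On a set $S_0$ as above,
with $B_0$ small, we conclude that
\begin{gather}
(\omega_t-\omega_F)|_{T^v}=O(e^{-\eps t})\, ,\qquad
c(\omega_t)-t^2\omega_B=O(e^{-\eps t})\, ,\label{blocks}\\
\omega_t^{2b}=\omega_{sf,t}^{2b}\, .\label{vol}
\end{gather}

{\it Claim 2.} After shrinking $B_0$, we have
$\omega_t=\omega_{sf,t}+\ddb\phi_t$ on $S_0$, with
$\sup|\phi_t|\leq Ce^{-\eps t}$.

{\it Proof of Claim 2.} Some smooth potential $\phi_t$ exists by
Lemmas \ref{lem:scal} and \ref{lem:sf}. By the first estimate in
\eqref{blocks} and Green's formula on a flat torus, its oscillation
on each fiber is $O(e^{-\eps t})$. Let $v$ be the integral of
$\omega_F^b$ over a fiber, and put
$$
m_t=\frac1{(b+1)v}\;q_*\Bigl(\phi_t\sum_{k=0}^b
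\omega_t^k\wedge\omega_{sf,t}^{b-k}\Bigr)\, .
$$
This is the mean of $\phi_t$ with respect to a probability measure on
the fiber, so $\phi_t-q^*m_t=O(e^{-\eps t})$. By \eqref{push} and the
second estimate in \eqref{blocks},
$$
\ddb m_t=\frac{q_*\bigl(\omega_t^{b+1}-\omega_{sf,t}^{b+1}\bigr)}
{(b+1)v}
=\frac1v\int_{\rm fiber}\left(c(\omega_t)-t^2\omega_B\right)\omega_t^b
=O(e^{-\eps t})\, .
$$
By the Poincar\'e and Dolbeault lemmas with bounds, $m_t$ differs on
a smaller ball from a pluriharmonic function by $O(e^{-\eps t})$.
Subtracting that function from $\phi_t$ proves Claim 2.

\smallskip
Take local holomorphic coordinates $(s,z)$ on $S_0$ in which $q$ is
the projection to $s$. In the coordinates $(t(s-s_0),z)$ the forms
$\omega_{sf,t}$ are uniformly positive and bounded in each $C^k$, on
balls of fixed radius. For large $t$, the estimate of the theorem now
follows from \eqref{vol}, Claim 2 and Lemma \ref{lem:savin}. For
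bounded $t$ it is trivial.

The $\omega_t$-orthogonal complement of $T^v$ is $\iota T^v$, which
is Lagrangian. By the estimate it converges to the kernel of
$\omega_F$, so this kernel is Lagrangian too. Hence $\pi$ is an
isometry from the tangent space to its dual for $\omega_{sf}$, and
the two forms define an almost quaternionic hermitian structure.
Since they are closed, it is hyper-K\"ahler
\cite[Lemma 6.8]{Hi1}.
\end{proof}

\section{Singular fibers over a Riemann surface}\label{sec:sing}

\noindent{\bf Assumption.} {\it In this section $X$ is a compact
Riemann surface of genus at least two, and $\cM$ is the moduli space
for a fixed rank $r$ and a degree prime to $r$.}

\smallskip
Then $\cM$ is smooth and hyper-K\"ahler, $h$ is proper, and the
spectral curves are smooth outside a proper algebraic subset of the
Hitchin base. Let $\Sigma_0$ be the spectral curve of an arbitrary
point of the base. The torus $\T=H^1(\Sigma_0,U(1))$ acts by twisting
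on $\cM_0=h^{-1}(B)$, where $B$ is a small ball around that point.
This action preserves $\pi$. Indeed, over the smooth curves
\eqref{ham} shows that $j\gamma$ is the Hamiltonian vector field of
$\ii\int_\Sigma\lambda\wedge\gamma$.

\begin{theorem}\label{thm:sym}
If $B$ is small enough, then for all $g\in\T$, $k\geq0$ and $t\geq1$
$$
\left|\nabla^k(g^*\omega_t-\omega_t)\right|\leq C_k\,e^{-\eps t}
\qquad\text{on }\cM_0\, ,
$$
where the norm and the connection are those of $\omega_t$.
\end{theorem}

We first need a rough bound for the curvature.

\begin{lemma}\label{lem:curv}
Over a bounded subset of the Hitchin base, the curvature of
$\omega_t$ is bounded by $Ct^6$.
\end{lemma}

\begin{proof}
By \eqref{dec1} and \eqref{hym}, $|\varphi|\leq C$ and
$|F|\leq Ct^2$. For a $1$-form $\eta$, the Bochner-Kodaira formula
bounds $\|\nabla\eta\|$ by the right side of the following
inequality. So the Kato and Sobolev inequalities give
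\begin{equation}\label{l4}
\|\eta\|_{L^4}\leq
C\left(t\|\eta\|+\|d_t\eta\|+\|d_t^*\eta\|\right)\, .
\end{equation}

Let $\sigma$ be the first positive eigenvalue of $d_t^*d_t$ on
sections of $\End(E)$. We claim that $\sigma\geq C^{-1}t^{-2}$. On
scalar endomorphisms the operator is independent of $t$. So by Lemma
\ref{lem:boch} we may take a trace free hermitian eigensection $s$
with $\|s\|=1$, and assume that $t^2\sigma$ is small. By \eqref{l4}
for $d_ts$, we have $\|\nabla s\|_{L^4}\leq Ct\sqrt\sigma$. By
Morrey's inequality, the ordered eigenvalues of $s$ have oscillation
at most $Ct\sqrt\sigma$ on $X$. Hence two consecutive ones are
separated, on all of $X$, by an interval of length at least $C^{-1}$.

The corresponding spectral projector $\Pi$ of $s$ is smooth, with
$0<\rk\Pi<r$ and $|d_t\Pi|\leq C|d_ts|$. We use the Chern-Weil
formula for its image, the equation \eqref{hym}, and the inequality
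$|\tr(\Pi[\varphi_1,\varphi_1^*])|\leq|[\varphi,\Pi]|^2$. They give
$$
\left|\deg({\rm im}\,\Pi)-\frac{\rk\Pi}r\deg E\right|
\leq C\|d_t\Pi\|^2\leq C\sigma\, .
$$
By coprimality the left side is at least $1/r$. This proves the
claim.

The Laplacian on $2$-forms is conjugate by $\Lambda$ to the one on
sections. So the Green's operators $G$ in both degrees have norm at
most $Ct^2$. By \cite[Theorem 5.1]{BS}, the curvature tensor is a sum
of three terms $\langle Gx,y\rangle$, where $x$ and $y$ are pointwise
bilinear expressions in harmonic $1$-forms. For unit vectors,
\eqref{l4} gives $\|x\|,\|y\|\leq Ct^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sym}]
We shrink $B$ when necessary.

\smallskip
{\it Claim 1.} On $\cM_0$ we have
$|g^*\mu_t-\mu_t|\leq Ce^{-\eps t}$.

{\it Proof of Claim 1.} By Lemma \ref{lem:boch}, the convex function
$\|t\varphi+d_ts\|^2$ is invariant under $s\mapsto s^*$. So there is
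a hermitian $s$ for which $t\varphi+d_ts$ is harmonic, and
$\|d_ts\|\leq\|t\varphi\|\leq Ct$. Let $\gamma$ be purely imaginary.
By \eqref{dmu}, the derivative of $\mu_t$ along the twist by $\gamma$
is
$$
2\re\langle u_\gamma,t\varphi+d_ts\rangle=2\re\ell_\gamma(s)
=\ell_\gamma(s)-\ol{\ell_{\ol\gamma}(s^*)}\, .
$$
Lemma \ref{lem:key} and the compactness of $\T$ prove Claim 1.

\smallskip
{\it Claim 2.} We have $g^*\omega_t=\omega_t+\ddb\phi_t$ on $\cM_0$,
where
$$
\phi_t=-2\int_t^\infty(g^*\mu_\tau-\mu_\tau)\,\frac{d\tau}\tau
=O(e^{-\eps t})\, .
$$

{\it Proof of Claim 2.} The function $\phi_t$ is continuous. By Lemma
\ref{lem:scal}, the current
$\Theta=g^*\omega_t-\omega_t-\ddb\phi_t$ is independent of $t$. The
locus of smooth spectral curves is regular, and there $g$ preserves
$\omega_{sf,t}$. Letting $t\to\infty$, Theorem \ref{thm:sf} shows
that $\Theta=0$ on this locus. So the local potentials of $\Theta$
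are continuous, and pluriharmonic outside a proper analytic subset.
They are therefore pluriharmonic. This proves Claim 2, and shows that
$\phi_t$ is smooth.

\smallskip
The forms $g^*\omega_t$ and $\omega_t$ have the same volume form,
because $g$ preserves $\pi$. Since $|\varphi|\leq C$, we have
$|dh(\xi)|\leq C|\xi|_t/t$. So for large $t$, the unit balls for
$t^6\omega_t$ with centers over a smaller ball than $B$ are
relatively compact in $\cM_0$. On them the metric $t^6\omega_t$ is
Ricci-flat, and has bounded curvature by Lemma \ref{lem:curv}. After
pull-back by the exponential map, there are holomorphic coordinates
on balls of fixed radius in which it is uniformly positive and
bounded in each $C^k$ (see \cite[Section 1]{TY}). We apply Lemma
\ref{lem:savin} to $t^6\phi_t$. The powers of $t$ are absorbed by
decreasing $\eps$.
\end{proof}

Now let $\Sigma_0$ be reduced, irreducible and nodal, with $\delta$
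nodes and normalization $\wt\Sigma_0$ of genus $\wt g$. The nearby
spectral curves with $\delta$ nodes form a manifold of dimension
$\wt g$. The direct images of line bundles on their normalizations
form an analytic subset $S\subset\cM_0$ of dimension $2\wt g$. This
is the integrable subsystem of \cite{Hi2}.

\begin{corollary}\label{cor:nodal}
The set $S$ is a regular submanifold, $\pi|_S$ is non-degenerate, and
on $S$
$$
|\omega_t-\omega_{sf,t}|\leq Ce^{-\eps t}\, ,
$$
where $\omega_{sf,t}$ belongs to $S$ and defines the norm.
\end{corollary}

\begin{proof}
The kernel $\T_0$ of $\T\to H^1(\wt\Sigma_0,U(1))$ fixes $S$
pointwise. Let $Z$ be the component of its fixed locus which contains
$S$. It is a complex symplectic submanifold. The Hamiltonian vector
fields of the components of $h$ are tangent to $Z$ and to the fibers.
So the fibers of $h|_Z$ have dimension at least $\frac12\dim Z$. A
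torsion free sheaf of rank one on $\Sigma_0$ is fixed by $\T_0$ only
if it is locally free at none of the nodes. Hence the central fiber
of $Z$ has dimension $\wt g$, and $Z=S$. The simultaneous
normalization shows that $S$ is regular.

Let $\ol\omega_t$ be the average of $\omega_t$ over $\T$. By Theorem
\ref{thm:sym} it is exponentially close to $\omega_t$, and by Claim 2
the difference is $\partial\db$-exact. On $S$, Lemma \ref{lem:sf}
therefore gives $\ol\omega_t=\omega_F+c(\ol\omega_t)$. For the metric
$\ol\omega_t$, the $\T_0$-equivariant map $t\pi$ from $T\cM$ to its
dual is an isometry up to a factor $1+O(e^{-\eps t})$. The same then
holds on the invariant part $TS$. So
$c(\ol\omega_t)=(1+O(e^{-\eps t}))\,t^2\omega_B$, which proves the
corollary.
\end{proof}

\end{document}
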